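\documentclass[12pt]{amsart}
\usepackage{amssymb,latexsym}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\h}{\mathcal{H}_k}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\baselineskip=17pt

\title{The spectrum of sums of Hecke eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda_f(n)$ be the normalized Hecke eigenvalues of a holomorphic cusp form $f$, and put $S_f(x)=\sum_{n\leq x}\lambda_f(n)$. We determine all limiting values of $S_f(x)/(x\log x)$ when $x\to\infty$ and $f$ varies arbitrarily with $x$. They form the interval $[\delta_2,1]$, where $\delta_2=-0.4555\ldots$ is an explicit constant. We also describe the forms that come close to the lower endpoint. The results are unconditional, require no relation between $x$ and the weight $k$, and hold for all real Euler products of degree two satisfying the Ramanujan bound. In degree one the corresponding constant, $-0.656999\ldots$, was determined by Granville and Soundararajan. Our proof is variational. As a by-product, we obtain $L(1,f)\leq (\frac49(1-\log 2)+o(1))(\log k)^2$ for forms of level one.
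\end{abstract}

\maketitle

\section{Introduction}

Write $\h$ for the set of Hecke eigenforms in the space of holomorphic cusp forms of even weight $k$ for $SL(2,\mathbb{Z})$. The normalized eigenvalues $\lambda_f(n)$ of a form $f\in\h$ are real, and by Deligne's theorem there are angles $\theta_f(p)\in[0,\pi]$ with
\begin{equation}\label{Euler}
L(s,f)=\sum_{n=1}^{\infty}\frac{\lambda_f(n)}{n^s}=\prod_p\left(1-\frac{2\cos\theta_f(p)}{p^s}+\frac1{p^{2s}}\right)^{-1}.
\end{equation}
Hence $|\lambda_f(n)|$ is at most the divisor function $\tau(n)$, and the sums
$$S_f(x):=\sum_{n\leq x}\lambda_f(n)$$
satisfy $|S_f(x)|\leq (1+o(1))x\log x$, uniformly in $f$.

Sums of the maximal order $x\log x$ are the obstacle to bounding the least integer $n_f$ with $\lambda_f(n_f)<0$, a problem studied by Kowalski, Lau, Soundararajan and Wu \cite{KLSW} and by Matom\"aki \cite{Ma}. Lamzouri \cite{La} asked for which lengths $x$ such sums occur. He showed that they do occur for $x=(\log k)^A$ with any fixed $A>1$, and that on the generalized Riemann hypothesis they do not once $\log x/\log\log k\to\infty$. Large sums have since been related to zeros of $L(s,f)$ in \cite{FGHT} and \cite{KKT}, and the typical size of $S_f(x)$ has been investigated in \cite{HLW} and \cite{XuZh}.

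Here we ask which \emph{values} the large sums can take. The upper bound $x\log x$ is attained when all the $\lambda_f(p)$ are close to $2$. The question is how negative $S_f(x)$ can be, since multiplicativity prevents the terms from all being negative.

For real multiplicative functions bounded by $1$ this question is well known. Hall \cite{Ha} proved Heath-Brown's conjecture that the mean values of completely multiplicative functions stay away from $-1$. Granville and Soundararajan \cite{GrSo} then showed that the set of their limiting values, which they called the \emph{spectrum}, is $[\delta_1,1]$, where
$$\delta_1=1-2\log(1+\sqrt e)+4\int_1^{\sqrt e}\frac{\log t}{1+t}\,dt=-0.656999\ldots.$$
In particular, for large $x$ at least $17.15\%$ of the integers up to $x$ are quadratic residues modulo any prime.

To state the answer for $GL_2$, let $W$ be the continuous solution of
\begin{equation}\label{DefW}
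uW'(u)=W(u)-4W(u-1)\quad (u>1),\qquad W(u)=u\quad(0\leq u\leq1).
\end{equation}
Its least positive zero is $u_1=2.2352\ldots$, and we set
$$\delta_2:=\frac{W(1+u_1)}{1+u_1}=-0.4555\ldots,\qquad \alpha:=\frac1{1+u_1}=0.3090\ldots.$$
A more explicit expression for $\delta_2$ is given in \eqref{Delta} below.

\begin{cor}\label{Spectrum}
Let $\ep>0$, and let $x$ be sufficiently large in terms of $\ep$ alone. For every weight $k$ and every $f\in\h$ we have
$$(\delta_2-\ep)\,x\log x\leq S_f(x)\leq(1+\ep)\,x\log x.$$
Conversely, let $\gamma\in[\delta_2,1]$. As $k\to\infty$ with $x$ fixed, a positive proportion of the forms $f\in\h$ satisfy $|S_f(x)-\gamma x\log x|<\ep x\log x$.
\end{cor}

This comes from a theorem on general Euler products of degree two. For a multiplicative function $\lambda$, define $\Lambda_\lambda$ by $\lambda(n)\log n=\sum_{d\mid n}\Lambda_\lambda(d)\lambda(n/d)$. Let $\F$ be the class of real multiplicative functions with $|\Lambda_\lambda(n)|\leq 2\Lambda(n)$ for all $n$. These are the real members of the class $\mathcal{C}(2)$ of Granville, Harper and Soundararajan \cite{GHS}, and $\lambda_f\in\F$ by \eqref{Euler}.

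\begin{thm}\label{Main}
The following statements hold as $x\to\infty$, uniformly for $\lambda\in\F$.
\begin{enumerate}[\upshape (i)]
\item We have
$$\sum_{n\leq x}\lambda(n)\geq(\delta_2+o(1))\,x\log x.$$
There is equality for $\lambda=\tau\chi$, where $\chi$ is completely multiplicative with $\chi(p)=1$ for $p\leq x^\alpha$ and $\chi(p)=-1$ for $p>x^\alpha$.
\item Whenever there is equality in \textup{(i)}, we have
$$\sum_{p\leq x^\alpha}\frac{2-\lambda(p)}p+\sum_{x^\alpha<p\leq x}\frac{2+\lambda(p)}p=o(1).$$
\item Fix $\ep>0$. If $\sum_{n\leq y}\lambda(n)\leq0$ for some $y\in[x^\ep,x]$, then
$$\Big|\sum_{n\leq x}\lambda(n)\Big|\leq(|\delta_2|+o(1))\,x\log x.$$
\end{enumerate}
\end{thm}

The theorem applies equally to holomorphic newforms of any level with real coefficients, and so to elliptic curves over $\mathbb{Q}$. It also shows that if $\chi$ is completely multiplicative with values $\pm1$ and $x$ is large, then at least $27.2\%$ of the pairs $(a,b)$ with $ab\leq x$ have $\chi(a)=\chi(b)$.

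One step of the proof has an application to $L$-values. The Weyl bound of Jutila and Motohashi \cite{JuMo} allows one to truncate the series for $L(1,f)$ at $k^{2/3+\ep}$, and Deligne's bound then gives $L(1,f)\leq(\frac29+o(1))(\log k)^2$. We save a factor $2-2\log2$. This is parallel to the factor $2-2/\sqrt e$ that Stephens \cite{St} saved for quadratic characters.

\begin{thm}\label{LOne}
For $f\in\h$ we have, as $k\to\infty$,
$$L(1,f)\leq\left(\frac49(1-\log2)+o(1)\right)(\log k)^2.$$
\end{thm}

As in \cite{GrSo}, we first pass to an integral equation. Its solution $M$ is the convolution square of a solution $\sigma$ of the degree one equation, and we use the bound for $\sigma$ from \cite{GrSo} as an a priori estimate. That bound does not yield the sharp constant, because the two problems have different extremal functions: in degree one the sign of $\chi(p)$ changes at $x^{0.3775\ldots}$ rather than at $x^{0.3090\ldots}$.

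Instead of estimating every solution, we show that an extremal one exists and study it alone. By the bang-bang principle of optimal control, the extremal choice at the primes of size $x^t$ is dictated by the sign of $M(1-t)$. So it is enough to prove that the extremal $M$ has exactly one zero. The average of $|M|$ is monotone, and each zero forces it to drop by a definite amount. Together with a nearly sharp bound for this average at the first zero, this confines all the zeros to a short interval. An exact identity then shrinks the interval to a point.

Our results concern the size of large sums, and not the range of $x$ in which they occur. In particular we do not prove the conjecture $n_f\ll_\ep k^\ep$, nor do we remove the Riemann hypothesis from the result of \cite{La}.

\section{An integral equation: proofs of Theorem \ref{Main} and Corollary \ref{Spectrum}}

Call a measurable function $h$ on $(0,\infty)$ \emph{admissible} if $0\leq h(t)\leq2/t$ and
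$$T(u):=\int_0^uh(t)\,dt<\infty\quad\text{for all }u>0.$$
One should think of $2-2th(t)$ as the average of $\lambda(p)$ over the primes near $x^t$. Functions that agree almost everywhere are identified.

All convolutions of functions of a real variable are taken on $[0,\infty)$. We write $\mathbf{e}_t$ for the unit mass at $t$, and $y^+=\max(y,0)$. If $\phi$ is locally integrable on $[0,\infty)$, put
$$E_\phi=\mathbf{e}_0+\sum_{j\geq1}\frac{(-1)^j}{j!}\phi^{*j},\qquad\text{so that}\quad E_{\phi+\psi}=E_\phi*E_\psi.$$
For admissible $h$ we define $\sigma_h=1*E_h$ and $M_h=\sigma_h*\sigma_h$. Explicitly,
\begin{equation}\label{Series}
M_h(u)=u+\sum_{j\geq1}\frac{(-2)^j}{j!}\int(u-t_1-\dots-t_j)^+\,h(t_1)\cdots h(t_j)\,dt_1\cdots dt_j.
\end{equation}
We put $m_h(u)=M_h(u)/u$, and omit the subscript when $h$ is understood. Note that $m(u)\to1$ as $u\to0$. For $c>0$ the function $ch(ct)$ is again admissible, and it replaces $m(u)$ by $m(cu)$. We refer to this as rescaling.

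It is immediate from the definition that
\begin{equation}\label{Perturb}
M_{h+\phi}=M_h*E_{2\phi}.
\end{equation}
Multiplication by the variable is a derivation for convolution, so $tE_{2h}=-2(th)*E_{2h}$. Applying this to $M=1*1*E_{2h}$ gives
\begin{equation}\label{IntEq}
uM(u)=2\int_0^u\big(1-th(t)\big)M(u-t)\,dt.
\end{equation}

For $a>0$, let $h_a(t)=0$ for $t\leq a$ and $h_a(t)=2/t$ for $t>a$. Differentiating \eqref{IntEq} shows that $M_{h_1}=W$, and hence
\begin{equation}\label{Step}
M_{h_a}(u)=aW(u/a).
\end{equation}
Let $Q(u)=\int_1^{u-1}\frac{\log t}{1+t}dt$ for $u\geq2$, and $Q(u)=0$ for $u<2$. From \eqref{DefW} we get $uW''(u)=-4W'(u-1)$. Thus for $1\leq u\leq3$ we have $W'(u)=1-4\log u+16Q(u)$ and
\begin{equation}\label{Explicit}
W(u)=5u-4-4u\log u+16\int_0^uQ(t)\,dt.
\end{equation}
Moreover $(W(u)/u)'=-4W(u-1)/u^2$, so $W(u)/u$ decreases on $[1,1+u_1]$. One finds from \eqref{Explicit} that $u_1=2.23528$ to five decimal places. Integrating by parts,
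\begin{equation}\label{Delta}
\begin{aligned}
\delta_2&=1-4\int_0^{u_1}\frac{W(t)}{(1+t)^2}\,dt\\
&=1-4\log(1+u_1)+16\int_1^{u_1}\frac{\log t}{1+t}\,dt-64\int_2^{u_1}\frac{Q(t)}{1+t}\,dt.
\end{aligned}
\end{equation}
The last three terms have absolute values $4.6964\ldots$, $3.2604\ldots$ and $0.0195\ldots$. In particular $|\delta_2|>0.455$.

The heart of the paper is the following result, which is proved in Section 4.

\begin{pro}\label{Extremal}
Let $h$ be admissible, and suppose that $M_h$ has a zero in $(0,V]$. Then $|m_h(V)|\leq|\delta_2|$. Equality holds only when $h=h_{\alpha V}$ on $(0,V)$, and then $m_h(V)=\delta_2$.
\end{pro}

To deduce Theorem \ref{Main} we need two lemmas. For a finite non-negative measure $\nu$ on $[0,1]$, put
$$\Phi_\nu(u)=u+\sum_{j\geq1}\frac{(-1)^j}{j!}\int(u-t_1-\dots-t_j)^+\,d\nu(t_1)\cdots d\nu(t_j).$$

\begin{lem}\label{Compact}
Let $\nu_i$ be non-negative measures on $[0,1]$ of bounded total mass, such that
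\begin{equation}\label{Density}
\limsup_{i\to\infty}\nu_i([s,t])\leq4\log(t/s)\qquad(0<s<t\leq1).
\end{equation}
There are $c\geq0$ and an admissible $h$ such that, along a subsequence, $\nu_i$ tends weakly to $c\,\mathbf{e}_0+2h(t)dt$ and $\Phi_{\nu_i}$ tends to $e^{-c}M_h$ uniformly on $[0,1]$.
\end{lem}

\begin{proof}
Pass to a weakly convergent subsequence, with limit $\nu$. By \eqref{Density}, the restriction of $\nu$ to $(0,1]$ has a density bounded by $4/t$. So $\nu$ has the stated form, where we take $h(t)=0$ for $t>1$. The integrands defining $\Phi$ are continuous and the masses are bounded, so $\Phi_{\nu_i}\to\Phi_\nu$ pointwise. The convergence is uniform because $\Phi_{\nu_i}$ has Lipschitz constant at most $\exp(\nu_i([0,1]))$. Finally, $\Phi_\nu=e^{-c}M_h$ by \eqref{Series} and the binomial theorem.
\end{proof}

Given $\lambda\in\F$ and $x\geq2$, consider the non-negative measure
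$$\nu_{\lambda,x}=\sum_{1<n\leq x}\frac{2\Lambda(n)-\Lambda_\lambda(n)}{n\log n}\,\mathbf{e}_{\log n/\log x}.$$
The next lemma is a degree two version of the structure theorem of \cite{GrSo}.

\begin{lem}\label{Limit}
Let $\lambda_i\in\F$ and $x_i\to\infty$. There are $\Theta\in[0,1]$ and an admissible $h$ such that, along a subsequence,
$$\frac1{x_i^u\log x_i}\sum_{n\leq x_i^u}\lambda_i(n)\to\Theta M_h(u)$$
uniformly on compact subsets of $(0,1]$. If $\Theta=0$, the total mass of $\nu_{\lambda_i,x_i}$ tends to infinity. If $\Theta>0$, then $\nu_{\lambda_i,x_i}$ tends weakly to $\log(1/\Theta)\,\mathbf{e}_0+2h(t)dt$.
\end{lem}

\begin{proof}
The measures $\nu_i=\nu_{\lambda_i,x_i}$ satisfy \eqref{Density} by Mertens' theorem. We may assume that their masses either tend to infinity or are bounded. We drop the index $i$.

In the first case, let $g$ be the multiplicative function with $\Lambda_g=\Lambda_\lambda/2$. Then $-1\leq g(n)\leq1$ and $\lambda(n)=\sum_{ab=n}g(a)g(b)$. Hall and Tenenbaum \cite{HaTe} proved that every multiplicative function $g$ with values in $[-1,1]$ satisfies
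$$\sum_{n\leq y}g(n)\ll y\exp\bigg(-0.32\sum_{p\leq y}\frac{1-g(p)}p\bigg),$$
with an absolute implied constant. Fix $\ep>0$. By \eqref{Density} we have $\nu([0,\ep/2])\to\infty$, so the right-hand side is $o(y)$ uniformly for $y\geq x^{\ep/2}$. The hyperbola method now gives $\sum_{n\leq y}\lambda(n)=o(y\log y)$ uniformly for $y\geq x^\ep$, and we take $\Theta=0$.

In the second case, write $\lambda(n)=\sum_{d\mid n}r(d)\tau(n/d)$. Then
$$\sum_{d\geq1}\frac{r(d)}{d^s}=\exp\bigg(-\sum_{n\geq2}\frac{2\Lambda(n)-\Lambda_\lambda(n)}{n^s\log n}\bigg),$$
so that $\sum_{d\leq x}|r(d)|/d\leq\exp(\nu([0,1]))\ll1$. Since $\sum_{n\leq y}\tau(n)=y\log y+O(y)$ for $y\geq 1$, we obtain for $0<u\leq1$
$$\frac1{x^u\log x}\sum_{n\leq x^u}\lambda(n)=\sum_{d\leq x^u}\frac{r(d)}d\left(u-\frac{\log d}{\log x}\right)+O\left(\frac1{\log x}\right).$$
On expanding the exponential, the last sum is seen to be $\Phi_\nu(u)$. We conclude by Lemma \ref{Compact}, with $\Theta=e^{-c}$.
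\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
It suffices to consider sequences $\lambda_i,x_i$ along which the conclusion of Lemma \ref{Limit} holds.

If $M_h(1)<0$, then $M_h$ has a zero in $(0,1)$, so $M_h(1)\geq\delta_2$ by Proposition \ref{Extremal}. Hence $\Theta M_h(1)\geq\delta_2$ in all cases, which is the inequality in (i). For $\lambda=\tau\chi$ the measures $\nu_{\lambda,x}$ tend to $2h_\alpha(t)dt$. The limit is then $\alpha W(1/\alpha)=\delta_2$, by \eqref{Step}.

If $\Theta M_h(1)=\delta_2$, then Proposition \ref{Extremal} forces $\Theta=1$ and $h=h_\alpha$ on $(0,1)$. Therefore $\nu_{\lambda_i,x_i}$ has mass $o(1)$ on $[0,\alpha]$ and mass $4\log(1/\alpha)+o(1)$ on $(\alpha,1]$. With Mertens' theorem this gives (ii).

In (iii) we may assume that $\Theta>0$. By uniform convergence, $M_h(u)\leq0$ for some $u\in[\ep,1]$. So $M_h$ has a zero in $(0,1]$, and Proposition \ref{Extremal} applies.
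\end{proof}

\begin{proof}[Proof of Corollary \ref{Spectrum}]
The first assertion follows from Theorem \ref{Main}(i) and Deligne's bound. For the second, observe that $S_f(x)/(x\log x)$ is the value at $(\theta_f(p))_{p\leq x}$ of a continuous function on the cube $[0,\pi]^{\pi(x)}$. This function equals $1+o(1)$ at the origin, and equals $\delta_2+o(1)$ at the vertex corresponding to $\tau\chi$. So for large $x$ it is within $\ep$ of $\gamma$ on a non-empty open set. By a theorem of Serre \cite{Se} (see also \cite{CDF}), as $k\to\infty$ the points $(\theta_f(p))_{p\leq x}$, $f\in\h$, equidistribute with respect to the product of the $p$-adic Plancherel measures. This measure has positive density in the interior of the cube, and the result follows.
\end{proof}

\section{The average of $M$ up to its first zero: Proof of Theorem \ref{LOne}}

For admissible $h$, define
$$J(u)=\frac2{u^2}\int_0^u|M(t)|\,dt.$$
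Since $|1-th(t)|\leq1$, equation \eqref{IntEq} gives
\begin{equation}\label{Monotone}
|m(u)|\leq J(u)\qquad\text{and}\qquad J'(u)=\frac2u\big(|m(u)|-J(u)\big)\leq0.
\end{equation}
Thus $J$ is non-increasing, with limit $1$ at $0$. The corresponding average of $|\sigma|$ plays a similar role in \cite{GrSo}. The following lemma bounds $J$ at the first zero of $M$. The bound is close to optimal, since for $M=W$ one has $J(u_1)=0.604\ldots$, while $2-2\log2=0.613\ldots$.

\begin{lem}\label{FirstZero}
Suppose that $M\geq0$ on $[0,1]$ and $M(1)=0$. Then
\begin{equation}\label{Mass}
J(1)\leq2\int_0^1th(t)\,dt
\end{equation}
and
\begin{equation}\label{JUpper}
J(1)\leq\frac{2-2\log2}{1+G(T(1/2))},
\end{equation}
where $G(y)=y-\frac52+3e^{-y/2}-\frac12e^{-y}$. The function $G$ is increasing for $y\geq0$, and $G(0)=0$.
\end{lem}

\begin{proof}
We use \eqref{IntEq} at $u=1$ together with $M(1-t)\leq(1-t)J(1-t)$. This gives
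\begin{equation}\label{First}
J(1)=2\int_0^1th(t)M(1-t)\,dt\leq2\int_0^1h(t)J(1-t)\,t(1-t)\,dt,
\end{equation}
which implies \eqref{Mass}.

On $(0,1]$ we have $|M|=M$, so \eqref{IntEq} and \eqref{Monotone} show that
$$J'(u)=-\frac4{u^3}\int_0^uth(t)M(u-t)\,dt.$$
Integrating over $u$ we obtain
$$1-J(1)=4\int_0^1th(t)\int_0^{1-t}\frac{M(y)}{(y+t)^3}\,dy\,dt.$$
For $w\leq1-t$ we have $\int_0^wM(y)dy\geq J(1-t)\int_0^wy\,dy$, as $J$ is non-increasing. The weight $(y+t)^{-3}$ is positive and decreasing in $y$. Hence, by partial integration, the inner integral is at least
$$J(1-t)\int_0^{1-t}\frac{y\,dy}{(y+t)^3}=J(1-t)\frac{(1-t)^2}{2t}.$$
Thus $1-J(1)\geq2\int_0^1h(t)J(1-t)(1-t)^2dt$. Subtracting \eqref{First}, we arrive at
\begin{equation}\label{Second}
1-2J(1)\geq2\int_0^1h(t)J(1-t)(1-t)(1-2t)\,dt.
\end{equation}

For $t>1/2$ we use $h(t)J(1-t)\leq2/t$. This range contributes at least
$$4\int_{1/2}^1(1-t)(1-2t)\frac{dt}t=4\log2-3$$
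to the right-hand side of \eqref{Second}. For $t\leq1/2$ we use $J(1-t)\geq J(1)$. In this range $(1-t)(1-2t)$ is non-negative and decreasing. So, given $y=T(1/2)$, its integral against $h$ is smallest when $h=h_s$ with $s=\frac12e^{-y/2}$. Therefore
$$\int_0^{1/2}h(t)(1-t)(1-2t)\,dt\geq2\int_s^{1/2}(1-t)(1-2t)\frac{dt}t=G(y).$$
The last equality also shows that $G$ is increasing. We conclude that $1-2J(1)\geq4\log2-3+2J(1)G(y)$, which is \eqref{JUpper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LOne}]
Jutila and Motohashi \cite{JuMo} showed that $L(1/2+it,f)\ll_\eta(k+|t|)^{1/3+\eta}$ for all real $t$ and all $\eta>0$. Perron's formula, truncated at height $y^{1/4}$, then yields
$$S_f(y)\ll_\eta(ky)^\eta\big(y^{3/4}+y^{1/2}k^{1/3}\big).$$
Fix $\ep>0$ and put $x=k^{2/3+\ep}$. It follows that $S_f(y)\ll y^{1-c}$ for $y\geq x$, with some $c=c(\ep)>0$. By partial summation,
$$\frac{L(1,f)}{(\log x)^2}=\int_0^1\frac{S_f(x^u)}{x^u\log x}\,du+o(1).$$
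The integrand is bounded. Along a subsequence given by Lemma \ref{Limit}, the right-hand side therefore tends to $\Theta\int_0^1M(u)du$, and moreover $\Theta M(1)=0$. If $\Theta>0$, let $v\leq1$ be the least positive zero of $M$. After rescaling, Lemma \ref{FirstZero} gives
$$\int_0^1M(u)\,du\leq\frac{J(1)}2\leq\frac{J(v)}2\leq1-\log2.$$
So $L(1,f)\leq(1-\log2+o(1))(\log x)^2$ in all cases, and we let $\ep\to0$.
\end{proof}

\section{The extremal problem: Proof of Proposition \ref{Extremal}}

Throughout this section $D=0.657$, so that $D>|\delta_1|$. We shall use the following result of Granville and Soundararajan.

\begin{thm}[Theorem 5.1 of \cite{GrSo}]\label{GS}
Let $\chi:[0,\infty)\to[-1,1]$ be measurable and equal to $1$ on $[0,1]$. Let $\sigma$ be the solution of $u\sigma(u)=\int_0^u\chi(t)\sigma(u-t)dt$ that equals $1$ on $[0,1]$. If $\int_0^{u_0}(1-\chi(t))\,dt/t=1$, then $|\sigma(u)|\leq|\delta_1|$ for all $u\geq u_0$.
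\end{thm}

We claim that for every admissible $h$,
\begin{equation}\label{Sigma}
\begin{cases}
1-T(u)\leq\sigma_h(u)\leq1-T(u)+\frac12T(u)^2&\text{if }T(u)\leq1,\\
|\sigma_h(u)|\leq D&\text{if }T(u)\geq1.
\end{cases}
\end{equation}
If $T(u)\leq1$, the series defining $\sigma_h(u)$ alternates and its terms decrease in absolute value. This gives the first line, and also the second when $T(u)=1$. Next, $\sigma_h$ satisfies the equation of Theorem \ref{GS} with $\chi(t)=1-th(t)$, by the argument that gave \eqref{IntEq}. If $T(u)>1$, we replace $h$ by zero on $(0,\ep)$, rescale, apply the theorem, and let $\ep\to0$. This proves the claim. In particular $|\sigma_h|\leq1$, and every positive zero $v$ of $M_h=\sigma_h*\sigma_h$ has $T(v)\geq1$.

Our first lemma limits how quickly $M$ can move away from a zero. What matters is that only the values of $h$ up to $v/2$ are involved.

\begin{lem}\label{Slope}
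If $T(v)\geq1$, then
$$|M'(v)|\leq0.432+1.314\exp\big(\max(0.44,\,T(v/2))\big).$$
\end{lem}

\begin{proof}
Write $y=T(v/2)$. Put $s=D$ if $y\geq0.44$, and $s=\max(D,1-y+y^2/2)$ otherwise. The function $1-t+t^2/2$ decreases on $[0,1]$ and is less than $D$ at $t=0.44$. So \eqref{Sigma} gives $|\sigma(w)|\leq s$ for all $w\geq v/2$.

The function $\sigma$ is absolutely continuous, with $\sigma(0)=1$ and $\int_0^{v/2}|\sigma'(t)|dt\leq e^y-1$. Differentiating $M(v)=2\int_{v/2}^v\sigma(w)\sigma(v-w)dw$, we get
$$M'(v)=2\sigma(v)-\sigma(v/2)^2+2\int_{v/2}^v\sigma(w)\sigma'(v-w)\,dw.$$
Consequently
$$|M'(v)|\leq2D+s^2+2s(e^y-1)=2D-1+(1-s)^2+2se^y\leq0.432+2se^y.$$
Finally, $se^y\leq D\exp(\max(0.44,y))$, because $(1-t+t^2/2)e^t$ is increasing.
\end{proof}

We also need the following comparison principle. Arguments of this type were used for the first sign change in \cite{KLSW} and \cite{Ma}.

\begin{lem}\label{Compare}
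Let $h$ and $\tilde h$ be admissible, with $\tilde h\leq h$ on $(0,V)$. If $M_h\geq0$ on $[0,V]$, then $M_{\tilde h}\geq M_h$ on $[0,V]$.
\end{lem}

\begin{proof}
This follows from \eqref{Perturb}, since $E_{2(\tilde h-h)}-\mathbf{e}_0$ is a non-negative measure on $[0,V]$.
\end{proof}

The next lemma deals with solutions that touch zero without changing sign.

\begin{lem}\label{Touch}
If $M\geq0$ on $[0,V]$ and $M$ has a zero in $(0,V]$, then $m(V)\leq3/8$.
\end{lem}

\begin{proof}
Rescale so that $V=1$, and let $A(u)=2\int_0^uh(t)(1-t/u)dt$. We have $(1-s-t)^+\leq(1-s)^+(1-t)^+$ for $s,t\geq0$. So if $A(u)\leq1$, the terms of \eqref{Series} decrease in absolute value, and $m(u)\geq1-A(u)$. As $M$ has a zero and $A$ is non-decreasing, it follows that $A(1)\geq1$. By Lemma \ref{Compare}, replacing $h$ by $h/A(1)$ does not decrease $m(1)$. It therefore suffices to prove that $m(1)\leq3/8$ whenever $A(1)=1$.

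Let $X_1,X_2,\dots$ be independent random variables with density $2h(t)(1-t)$ on $(0,1)$. Then \eqref{Series} reads
$$m(1)=\sum_{j\geq0}\frac{(-1)^j}{j!}R_j,\qquad R_j=\ex\left(\frac{(1-X_1-\dots-X_j)^+}{(1-X_1)\cdots(1-X_j)}\right),$$
and $1=R_0=R_1\geq R_2\geq\dots\geq0$. Hence
$$m(1)\leq\frac{R_2}2-\frac{R_3}6+\frac{R_4}{24}\leq\frac{R_2}2-\frac{R_3}8.$$
Put $Y_i=X_i/(1-X_i)$ and $Z=Y_1Y_2+Y_1Y_3+Y_2Y_3$. A direct calculation gives
$$1-R_2=\ex\min(1,Y_1Y_2),\qquad1-R_3=\ex\min(1,Z+2Y_1Y_2Y_3).$$
We always have
$$\min(1,Z+2Y_1Y_2Y_3)\leq\frac43\sum_{1\leq i<j\leq3}\min(1,Y_iY_j).$$
Indeed, if $Z\geq3/4$ the right-hand side is at least $1$, and otherwise $Y_1Y_2Y_3\leq(Z/3)^{3/2}\leq Z/6$. Thus $1-R_3\leq4(1-R_2)$, which is the same as $R_2/2-R_3/8\leq3/8$.
\end{proof}

Let $\mu$ be the supremum of $|m_h(V)|$ over all pairs $(h,V)$ such that $h$ is admissible and $M_h$ has a zero in $(0,V]$. The pair $(h_\alpha,1)$ and \eqref{Monotone} show that
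\begin{equation}\label{MuLower}
0.455<|\delta_2|\leq\mu\leq1.
\end{equation}
We call a pair \emph{extremal} if it attains this supremum.

\begin{lem}\label{Exist}
An extremal pair exists.
\end{lem}

\begin{proof}
Consider a pair $(h,1)$ as above with $|M(1)|>0.455$, and let $w\leq1$ be least with $T(w)=1$. If $w\leq1/20$, then \eqref{Sigma} would give
$$|M(1)|\leq2\int_0^{1/2}|\sigma(t)\sigma(1-t)|\,dt\leq D^2+2D(1-D)w<0.455.$$
So $w>1/20$. It follows that $T(1)\leq1+2\log20$, and that $M$ has a zero in $[1/20,1]$.

Now take a sequence of such pairs with $|M(1)|\to\mu$, and apply Lemma \ref{Compact} to the corresponding measures $2h(t)dt$. We obtain $c\geq0$ and an admissible $\tilde h$ such that $M_{\tilde h}$ has a zero in $[1/20,1]$ and $e^{-c}|M_{\tilde h}(1)|=\mu$. The pair $(\tilde h,1)$ is extremal.
\end{proof}

We next show that all the zeros of an extremal solution lie close together.

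\begin{lem}\label{Cluster}
Let $(h,V)$ be extremal, rescaled so that the least positive zero of $M$ is $1$. Let $z$ be the largest zero of $M$ in $(0,V]$. Then $z^2<1.2$.
\end{lem}

\begin{proof}
By \eqref{Monotone} we have
$$\mu V^2\leq V^2J(V)=J(1)+\int_1^{V^2}|m(\sqrt y)|\,dy,$$
that is,
\begin{equation}\label{Deficit}
J(1)\geq\mu+\int_1^{V^2}\big(\mu-|m(\sqrt y)|\big)\,dy.
\end{equation}
The integrand is non-negative, by the definition of $\mu$.

Put $T_0=T(1/2)$ and $\kappa=0.432+1.314\exp(\max(0.44,T_0))$. For $v\geq1$ we have $T(v)\geq1$ and $T(v/2)\leq T_0+2\log v$. Lemma \ref{Slope} therefore gives $|M'(v)|\leq\kappa v^2$. Integrating this from a zero $v_0\in\{1,z\}$, we find that
$$|m(v)|\leq\frac\kappa2(v^2-v_0^2)\quad(v\geq v_0),\qquad|m(v)|\leq\frac{\kappa z}{2v}(z^2-v^2)\quad(1\leq v\leq z).$$
In particular $V^2\geq z^2+2\mu/\kappa$, since $|m(V)|=\mu$.

Suppose that $z^2\geq1.2$. Then the intervals
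$$[1,\,1.1],\qquad[z^2-0.1,\,z^2],\qquad[z^2,\,z^2+2\mu/\kappa]$$
lie in $[1,V^2]$ and do not overlap. When $v^2$ lies in the second one, $z/v\leq\sqrt{12/11}<1.08$. So they contribute at least
$$0.1\mu-0.0025\kappa,\qquad0.1\mu-0.0027\kappa,\qquad\mu^2/\kappa$$
respectively to the integral in \eqref{Deficit}. In view of \eqref{MuLower}, we obtain
\begin{equation}\label{JLower}
J(1)\geq0.546+\frac{0.207}\kappa-0.0052\kappa.
\end{equation}

We compare this with \eqref{JUpper}. If $T_0\geq1.7$, then \eqref{JUpper} gives $J(1)<0.442<\mu$, contrary to \eqref{Deficit}. The remaining values of $T_0$ are covered by the table below. Both bounds are non-increasing in $T_0$, so in each row we evaluate \eqref{JUpper} at the left endpoint and \eqref{JLower} at the right endpoint.
$$
\begin{array}{c|c|c|c}
T_0&\kappa&J(1)\text{ by \eqref{JUpper}}&J(1)\text{ by \eqref{JLower}}\\ \hline
{[0,\,0.44]}&<2.48&<0.614&>0.616\\
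{[0.44,\,0.6]}&<2.83&<0.599&>0.604\\
{[0.6,\,0.8]}&<3.36&<0.586&>0.590\\
{[0.8,\,1.1]}&<4.38&<0.566&>0.570\\
{[1.1,\,1.7]}&<7.63&<0.528&>0.533
\end{array}
$$
Every row is a contradiction, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Extremal}]
By Lemma \ref{Exist}, it suffices to show that every extremal pair $(h,V)$ has $h=h_{\alpha V}$ on $(0,V)$. Indeed, \eqref{Step} then gives $m(V)=\delta_2$, so that $\mu=|\delta_2|$. Normalize the pair as in Lemma \ref{Cluster}, and put
$$\eta=z-1,\qquad a=V-z,\qquad b=a+\eta=V-1.$$
Then $a>0$ and $0\leq\eta<0.096$.

\smallskip
\emph{Step 1. We show that $h_b\leq h\leq h_a$ on $(0,V)$.} Since $\mu>3/8$, Lemma \ref{Touch} shows that $M$ takes a negative value in $(0,V]$. Let $\phi$ be any bounded measurable function such that $h+\phi$ is admissible. By \eqref{Perturb} we have
$$M_{h+s\phi}(u)=M(u)-2s\int_0^u\phi(t)M(u-t)\,dt+O(s^2)\qquad(0\leq s\leq1),$$
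uniformly for $u\leq V$. For small $s$ this function still takes a negative value, and so has a zero in $(0,V]$. Extremality therefore implies that
$$M(V)\int_0^V\phi(t)M(V-t)\,dt\geq0.$$
As $\phi$ is arbitrary, we deduce that for almost all $t\in(0,V)$,
\begin{equation}\label{Bang}
h(t)=\begin{cases}0&\text{if }M(V)M(V-t)>0,\\ 2/t&\text{if }M(V)M(V-t)<0.\end{cases}
\end{equation}

Now $M(V-t)$ has the sign of $M(V)$ for $0<t<a$, and is positive for $b<t<V$. If $M(V)>0$, then \eqref{Bang} shows that $h$ vanishes on $(0,V)$ outside $[a,b]$. But then \eqref{Mass} gives $\mu\leq J(V)\leq J(1)\leq4\eta<0.4$, contradicting \eqref{MuLower}. Hence $M(V)<0$. By \eqref{Bang}, $h=0$ on $(0,a)$ and $h(t)=2/t$ on $(b,V)$, as claimed.

\smallskip
\emph{Step 2. We locate $a$ and $b$, and bound $M$ from below.} Lemma \ref{Compare} gives $M_{h_b}\geq M>0$ on $(0,1)$, so $bu_1\geq1$ by \eqref{Step}. If $au_1>1$, the same lemma would give $M(1)\geq M_{h_a}(1)>0$, which is false. Thus
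\begin{equation}\label{ab}
a\leq1/u_1\leq b=a+\eta.
\end{equation}
Since $0.447<1/u_1<0.448$, it follows that $a>0.35$ and
$$[1-b,\,z-a]\subset[0.456,\,0.746].$$
We apply Lemma \ref{Compare} once more, now with $h\leq h_{0.35}$ on $(0,0.35u_1)$. For $0.456\leq y\leq0.746$ we get, by \eqref{Step} and \eqref{Explicit},
$$M(y)\geq0.35\,W(y/0.35)\geq5y-1.4-4y\log(y/0.35).$$
The last function is concave. It exceeds $0.39$ at $y=0.456$ and exceeds $0.07$ at $y=0.746$. Therefore
\begin{equation}\label{MLower}
M(y)\geq0.07\qquad\text{for }1-b\leq y\leq z-a.
\end{equation}

\smallskip
\emph{Step 3. We show that $\eta=0$.} We write down \eqref{IntEq} at the two zeros $u=z$ and $u=1$. Using Step 1 and $z-b=1-a$, we get
\begin{align*}
\int_0^zM(y)\,dy&=\int_a^bth(t)M(z-t)\,dt+2\int_0^{1-a}M(y)\,dy,\\
\int_0^1M(y)\,dy&=\int_a^bth(t)M(1-t)\,dt+2\int_0^{1-b}M(y)\,dy.
\end{align*}
Subtracting, and using \eqref{MLower} and $0\leq th(t)\leq2$, we find that
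\begin{equation}\label{Identity}
\int_1^zM(y)\,dy=\int_a^b\Big(th(t)M(z-t)+\big(2-th(t)\big)M(1-t)\Big)\,dt\geq0.14\,\eta.
\end{equation}
On the other hand, for $1\leq v\leq z$ we have $T(v/2)\leq2\log(0.55/0.35)$, and Lemma \ref{Slope} gives $|M'(v)|<4$. Since $M(1)=M(z)=0$, the left-hand side of \eqref{Identity} is at most $\eta^2$. As $\eta<0.096$, this is possible only if $\eta=0$.

It now follows from \eqref{ab} that $a=b=1/u_1$ and $V=1+1/u_1$, so that $a=\alpha V$. By Step 1 we have $h=h_{\alpha V}$ on $(0,V)$, and the proof is complete.
\end{proof}

\end{document}
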